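\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\Q}_p}
\newcommand{\G}{\mathbf G}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\epsilon}
\newcommand{\bs}{\backslash}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{subsection}

\title[Sarnak's Density Conjecture in Type $A$]{Sarnak's Density Conjecture for All Congruence Subgroups of Cocompact Lattices of Type $A$}
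\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a cocompact arithmetic lattice of type $A$, inner or outer, of any rank and over any number field. We prove the Sarnak--Xue bound $m(\pi,\Gamma')\ll[\Gamma:\Gamma']^{2/p(\pi)+\eps}$ for every irreducible unitary representation $\pi$ and every congruence subgroup $\Gamma'$, together with the corresponding lattice point bound. Nothing is assumed about the level or the shape of $\Gamma'$. The proof is on the geometric side of the trace formula and does not use the endoscopic classification.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field and $\G$ an anisotropic, simply connected, absolutely almost simple $F$-group of type $A_{n-1}$. Thus $\G$ is the norm-one group of a division algebra or a special unitary group. We assume that $G=\G(F\otimes\R)$ is not compact. Its factors are among $\SL_n(\R)$, $\SL_n(\C)$, $\SL_{n/2}(\mathbb H)$ and $\mathrm{SU}(a,b)$.

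Fix a $\Q$-embedding $\mathrm{Res}_{F/\Q}\G\subset\GL_r$ and let $\Gamma\subset G$ be the cocompact lattice of integer points. A \emph{congruence subgroup} is any $\Gamma'\subset\Gamma$ that contains some principal congruence subgroup $\Gamma(N)$. We write $V=[\Gamma:\Gamma']$. We study three quantities attached to $\Gamma'$:
\begin{itemize}
\item[(i)] the multiplicities of non-tempered representations in $L^2(\Gamma'\bs G)$,
\item[(ii)] the number of elements of $\Gamma'$ in a ball,
\item[(iii)] the volumes in which $p$-adic conjugacy classes meet the closure of $\Gamma'$.
\end{itemize}
Bounds for (i) are the global motivation for the local estimates of Dalal, Gerbelli-Gauthier and Marshall \cite{DGM}. We prove the conjectured bounds for (i) and (ii) by estimating (iii) uniformly over all open subgroups.

\subsection{The density conjecture}

\subsubsection{Multiplicities}
For an irreducible unitary representation $\pi$ of $G$, write $m(\pi,\Gamma')$ for its multiplicity in $L^2(\Gamma'\bs G)$. Write $p(\pi)\in[2,\infty]$ for the infimum of those $t\ge2$ for which its $K_\infty$-finite matrix coefficients lie in $L^t(G)$. Discrete series have multiplicity of order $V$, and the trivial representation has multiplicity one. Sarnak and Xue \cite{SX} conjectured the interpolating bound $V^{2/p(\pi)+\eps}$ for principal congruence subgroups. Sarnak's density conjecture, as formulated by Golubev and Kamber \cite{GK}, asks for such bounds for all congruence subgroups.

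\subsubsection{Lattice points}
For $g\in K_\infty e^HK_\infty$ with $H$ dominant, put $\|g\|=e^{\rho(H)}$, where $\rho$ is the half-sum of the positive roots with multiplicity. The ball $B_X=\{\|g\|\le X\}$ has volume $X^{2+o(1)}$. The geometric form of the conjecture says that, on average, a conjugate of $\Gamma'$ has at most about $X^2/V+X$ points in $B_X$.

\subsubsection{Earlier work}
Sarnak and Xue treated $\SL_2(\R)$ and $\SL_2(\C)$, and \cite{FHMM} treats products of these groups uniformly in the lattice. In higher rank, the Kuznetsov formula gives density theorems for spherical representations at level $\Gamma_0(q)\subset\SL_n(\Z)$ \cite{Blo} and at principal level \cite{AB,JK,ABN}. The last of these papers also reaches certain compact inner forms. For unitary groups, the endoscopic classification gives bounds for cohomological representations at principal level, with restrictions on the group or the level \cite{Mar,MS,DGG}. For arbitrary congruence subgroups, the fixed point estimates of \cite{ABB,FL} save a small unspecified power of $V$.

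\subsection{Results}

\begin{thm}\label{thm:mult}
Let $\pi$ be an irreducible unitary representation of $G$ and let $\eps>0$. Then for every congruence subgroup $\Gamma'\subset\Gamma$,
\[
m(\pi,\Gamma')\ll_{\Gamma,\pi,\eps}V^{2/p(\pi)+\eps}.
\]
\end{thm}

\begin{thm}\label{thm:count}
For every congruence subgroup $\Gamma'\subset\Gamma$ and every $X\ge1$,
\[
\frac1V\sum_{\delta\in\Gamma/\Gamma'}\#\bigl(\delta\Gamma'\delta^{-1}\cap B_X\bigr)\ll_{\Gamma,\eps}(XV)^\eps\Bigl(\frac{X^2}V+X\Bigr).
\]
\end{thm}

Theorem \ref{thm:count} is the weak injective radius property of \cite{GK}, with the optimal parameter. See \cite{GK} for its application to optimal lifting and \cite{Lut} for spherical density. Theorem \ref{thm:mult} and Matsushima's formula give:

\begin{cor}
Let $p_i$ be the least value of $p(\pi)$ among the irreducible unitary $\pi$ with $H^i(\mf g,K_\infty;\pi)\ne0$. Then $\dim H^i(\Gamma',\C)\ll V^{2/p_i+\eps}$ for every congruence subgroup $\Gamma'$.
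\end{cor}

The passage from lattice points to multiplicities is that of \cite{SX,GK}. The main work is Theorem \ref{thm:classes}. It says that the conjugacy classes of height at most $V$ meet the closure of $\Gamma'$ in total volume $O(V^\eps)$. There are about $V$ such classes, so both the volume of each class and the number of classes that occur must be bounded without loss.

In Section \ref{sec:boxes} we show that volumes and numbers of integer points can be read off from a lattice of tangent vectors at each point. The first step is a $p$-adic form of Yomdin's quantitative Sard theorem \cite{Yom}. The second adapts the sum-map argument of Larsen--Pink \cite{LP} and Hrushovski \cite{Hru}. In Section \ref{sec:groups} we replace an arbitrary congruence subgroup by cosets that are algebraic of bounded degree.

Section \ref{sec:local} contains the local idea. We attach to a group element its flag of eigenspaces, as in the Grothendieck--Springer resolution. The Pl\"ucker coordinates of this flag can be taken relative to the Lie lattice of the subgroup, and they are then automatically bounded. This gives one inequality for each pair of roots, and these inequalities show that principal congruence subgroups are essentially the worst case. Sections \ref{sec:sum} and \ref{sec:mult} assemble the proof.

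\subsection{Generalizations}
We do not treat non-uniform lattices or groups of other types, and we do not address the conjecture on fixed vectors in \cite{DGM}. Sections \ref{sec:boxes} and \ref{sec:groups} make no real use of type $A$. The inequalities of \S\ref{ssec:ineq}, \S\ref{ssec:width} and Section \ref{sec:sum} do, and other types would need replacements for them. Our constants are ineffective because we use the Brauer--Siegel theorem.

\subsubsection*{Notational Conventions}
On $\Qb$ we take $|p|=1/p$ and $\val=-\log|\cdot|$. Its valuation ring is $\mc O$, and $\varpi^c$ denotes any element of valuation $c$. A \emph{lattice} in a $\Qb$-vector space is the $\mc O$-span of a basis. Its volume is the absolute value of the determinant of that basis, and $[L:L']=\vol L/\vol L'$.

``Bounded'' means bounded in terms of $\Gamma$ and the auxiliary small parameters, independently of $p$. A factor is \emph{negligible} if it is $O_\eps(N^\eps)$, or $O_\eps(X^\eps)$ when $X$ is present, for all $\eps>0$. The product $\prod_{p^l\|N}O(\log p^l)^{O(1)}$ is negligible. So at negligible cost we may \emph{fix}, up to $O(1)$ and at every $p^l\|N$, boundedly many real quantities of size $O(\log p^l)$.

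\section{Background}

\subsection{Conjugacy classes}
Let $K_p=\G(F\otimes\Q_p)\cap\GL_r(\Z_p)$ and $K=\prod_pK_p$, with principal congruence subgroups $K_p(p^l)$ and $K(N)$. By strong approximation, the closure $K'\subset K$ of $\Gamma'$ has index $V$. It contains $K(N)$ for some $N\ll V^{O(1)}$ \cite[\S6.1]{LS}.

Let $E=F$ if $\G$ is inner. Otherwise let $E$ be the quadratic extension over which $\G$ becomes inner. For each embedding $\sigma$ of $F$ in $\C$ or $\Qb$, fix an extension to $E$ and a compatible isomorphism $\G\simeq\SL_n$. We arrange that $K_p\subset\prod_\sigma\SL_n(\mc O)$, and put $\mf g_0=\bigoplus_\sigma\mf{sl}_n(\mc O)$. Call $p$ \emph{good} if $p>n$, $p$ is unramified in $E$, $K_p$ is hyperspecial, and its Lie lattice spans $\mf g_0$. We always take $N$ divisible by $4$ and by the finitely many other primes.

Every $\gamma\in\Gamma$ is semisimple. Its reduced characteristic polynomial $f\in\mc O_E[t]$ is monic with unit constant term. In the outer case, the roots of $\bar f$ are the inverses of the roots of $f$. Let $z_a^\sigma$ be the complex roots of $\sigma(f)$, put $h_a^\sigma=\log|z^\sigma_a|$, and define the \emph{height}
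\[
\rho(f)=\frac12\sum_{\sigma:F\to\C}\ \sum_{a<b}|h_a^\sigma-h_b^\sigma|.
\]
Since $\|g\|^2$ is the operator norm of $\bigwedge^*\Ad(g)$, the function $\|\cdot\|$ is submultiplicative. For the same reason, $\rho(f)\le\log X$ whenever $\gamma$ has a conjugate in $B_X$.

Let $O_f\simeq\G/\G_\gamma$ be the variety of semisimple elements with polynomial $f$. Put $D(f)=\det(1-\Ad\gamma\mid\mf g/\mf g_\gamma)$. This is a nonzero integer of $F$ with norm $O(e^{2\rho(f)})$. The trace form gives an invariant volume form on $\G/\G_\gamma$. Multiplying it by $D(f)^{1/2}$ gives measures $\mu_f$ on $O_f(F\otimes\R)$, on each $O_f(F\otimes\Q_p)$, and on finite products of these. For a subset $A$ of the group, $\mu_f(A)$ means the measure of $A\cap O_f$.

Let $\Xi$ be Harish-Chandra's spherical function, and let $K_N'$ be the projection of $K'$ to $\prod_{p\mid N}K_p$.

\begin{lem}\label{lem:geom}
For $X\ge1$,
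\[
\int_{\Gamma'\bs G}\sum_{\gamma\in\Gamma'}(\Xi\1_{B_X})(x^{-1}\gamma x)\,dx\ll(NX)^\eps V\sum_{\rho(f)\le\log X}\mu_f(K'_N)\prod_{p\mid D(f),\,p\nmid N}\mu_f(K_p).
\]
\end{lem}

\begin{proof}
Convolving on both sides with a bump function, we majorize $\Xi\1_{B_X}$ by a smooth compactly supported $\Psi$ whose Schwartz seminorms are $O(X^\eps)$. We use two theorems of Harish-Chandra \cite{HC}. First, every derivative of a normalized regular orbital integral of $\Psi$ is uniformly bounded by such a seminorm. Second, the normalized orbital integral at a singular semisimple element is a limit of one of these derivatives, times a constant that depends only on the centralizer. There are finitely many centralizers up to conjugacy, so $\int\Psi\,d\mu_f\ll X^\eps$.

The left side of the lemma is a constant times
\[
V\sum_\gamma\vol(\G_\gamma(F)\bs\G_\gamma(\mathbb A))\,O_\gamma(\Xi\1_{B_X}\otimes\1_{K'}),
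\]
where $\gamma$ runs over the conjugacy classes of $\G(F)$. Give the connected group $\G_\gamma$ its Tamagawa measure. An adelic class contains at most $|\ker^1(F,\G_\gamma)|$ rational classes. By \cite{Kot88}, this number times the Tamagawa number is $|\pi_0(Z(\widehat\G_\gamma)^{\mathrm{Gal}})|$, which is bounded.

By the product formula, the quotient measure on $O_f(\mathbb A)$ is a bounded multiple of $L(1)\,\mu_{f,\infty}\prod_pL_p(1)^{-1}\mu_{f,p}$. Here $L$ is the Artin $L$-function of the character lattice of $\G_\gamma$. This lattice has no invariants, and it splits over a field of bounded degree and discriminant $O(X^{O(1)})$. Hence $L(1)\ll X^\eps$ by Artin induction and Brauer--Siegel.

If $p\nmid ND(f)$, then $O_f\cap K_p$ is a single $K_p$-orbit with reductive stabilizer \cite[\S7]{Kot86}, so $L_p(1)^{-1}\mu_f(K_p)=1+O(p^{-2})$. At the other primes $L_p(1)^{-1}$ is bounded.
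\end{proof}

\subsection{Finite linear groups}\label{ssec:finite}
Let $\Delta\subset\GL_r(\F_p)$, with $p$ large in terms of $r$. Let $\Delta^+$ be the subgroup generated by the elements of order $p$. We use the following results.
\begin{enumerate}
\item[(F1)] \cite[Thm 0.2]{LP} There are normal subgroups $\Delta_3\subset\Delta_2\subset\Delta_1$ of $\Delta$ with the following properties. The group $\Delta_3$ is a $p$-group, $\Delta_2/\Delta_3$ is abelian of order prime to $p$, $\Delta_1/\Delta_2$ is a product of simple groups of Lie type in characteristic $p$, and $[\Delta:\Delta_1]$ is bounded.
\item[(F2)] \cite[Thms A, B, C, Rem 3.6]{Nor} The group $\Delta^+$ has bounded index in $H(\F_p)$. Here $H$ is a connected algebraic group, normalized by $\Delta$ and generated by the exponentials of the nilpotent elements of its Lie algebra. There is an abelian $p'$-subgroup $A\subset\Delta$ such that $[\Delta:A\Delta^+]$ is bounded.
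\item[(F3)] \cite[Thm A]{LiP} The group $\Delta^+$ is a product of $25$ Sylow $p$-subgroups.
\end{enumerate}

\subsection{Valued fields}
We also use two facts about valued fields.
\begin{enumerate}
\item[(V1)] \cite{Rob} The theory of algebraically closed nontrivially valued fields is model complete.
\item[(V2)] \cite[Thm 3.1]{DR} Let $R(a,y)$ be a polynomial over $\Qb$ of degree $D$ in $y$. Suppose its leading coefficient and discriminant have no zero in an open disc of radius $\delta$. Then its roots $y(a)$ are analytic on the concentric disc of radius $\delta/C_D$, where $C_D$ depends only on $D$.
\end{enumerate}

\section{Near-Critical Values and Points in Boxes}\label{sec:boxes}

\subsection{A Sard lemma}

\begin{dfn}
A \emph{chart} is a scheme $\mc Y\subset\mathbb A^m_{\Qb}$, given by equations, together with a polynomial map $\alpha$ to an affine space. Its \emph{complexity} is the maximum of $m$, the number of equations, and all the degrees. By a point of the chart we mean some $y\in\mc Y\cap\mc O^m$. We let $T_y$ be the set of vectors in $\mc O^m$ killed by the differentials of the equations at $y$.
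\end{dfn}

Products of charts, and fibres of coordinates of $\alpha$, are again charts of bounded complexity.

\begin{lem}\label{lem:sard}
Let $(\mc Y,\alpha)$ be a chart of bounded complexity, with $\alpha$ scalar. Then the values $\alpha(y)$ at the points with $|d\alpha(T_y)|\le\delta$ lie in $O(1)$ discs of radius $O(\delta)$.
\end{lem}

\begin{proof}
These points form a set $W$ defined by one of boundedly many formulas. The parameters are the coefficients of the chart, an element of absolute value $\delta$, and $p$. By (V1), every $a\in\alpha(W)$ has a preimage in $W$ that is algebraic over $a$ and the parameters. This holds in every model of the theory. By compactness, there are therefore nonzero polynomials $R_j(a,y_j)$ of bounded degree such that every $a\in\alpha(W)$ has a preimage $y\in W$ with $R_j(a,y_j)=0$ for all $j$. We may take them squarefree.

Consider all tuples $y(a)$ of branches of the $R_j$. Consider also the algebraic functions obtained by substituting such a tuple into an equation of $\mc Y$ or into $\alpha(y)-a$. Let $\Sigma$ be a set of bounded size that contains the zeros of the leading coefficients and discriminants of the $R_j$. Enlarge it to contain the zeros of each of these branches and functions that is not identically zero.

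Suppose that $a\in\alpha(W)$ has distance $\delta'>0$ from $\Sigma$. The tuple of branches through its preimage then lies in $\mc Y$ and is a section of $\alpha$. Hence $\|y'(a)\|\ge1/\delta$. By (V2), each nonzero branch $y_j$ is analytic and has no zero on a disc of radius $\delta'/C$ about $a$. It therefore has constant absolute value at most $1$ there, so $|y'_j(a)|\le C/\delta'$. Thus $\delta'\le C\delta$.
\end{proof}

\subsection{Points in boxes}
Let $E'$ be a fixed number field of degree $d$, and identify $E'\otimes\Qb$ with $\Qb^d$. A \emph{box} is a set $\mc B=\{a\in\mc O_{E'}:|\sigma(a)-c_\sigma|\le R_\sigma\}$, where $\sigma$ runs over the complex embeddings and $R_\sigma=R_{\bar\sigma}$. Put $\vol\mc B=\prod R_\sigma$.

For $p^l\|N$, let $\mf q_p$ be a product of $d$ discs about $0$ with $p^{O(l)}\mc O^d\subset\mf q_p\subset\mc O^d$. The radii need not be integer powers of $p$, and they need not be Galois invariant. Put $Q=\prod_p[\mc O^d:\mf q_p]$.

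\begin{lem}\label{lem:linear}
Suppose $\vol\mc B=Q$, and let $L_p\supset\mf q_p$ be lattices. The number of $a\in\mc B$ that lie in a given coset of $L_p$ for every $p\mid N$ is $O(\prod_p[L_p:\mf q_p])$.
\end{lem}

\begin{proof}
Differences of such points lie in $\mf l=\{a\in\mc O_{E'}:a\in L_p\text{ for all }p\mid N\}$. They are bounded for the norm $\sum|\sigma(a)|^2/R_\sigma^2$. Let $u_1,\dots,u_j$ be a basis of the intersection of $\mf l$ with their span, and let $w=\|u_1\wedge\dots\wedge u_j\|$. The number of points is $O(1/w)$.

For a set $I$ of $j$ embeddings, let $\Delta_I=\det(\sigma(u_i))_{\sigma\in I}$. Write $r_{p,\sigma}$ for the radii of $\mf q_p$. Since $L_p\supset\mf q_p$,
\[
|\Delta_I|_\infty\le w\prod_{\sigma\in I}R_\sigma,\qquad|\Delta_I|_p\le[L_p:\mf q_p]\prod_{\sigma\in I}r_{p,\sigma}.
\]
Choose $I$ with $\Delta_I\ne0$. The product of the Galois conjugates of $\Delta_I$ is a nonzero integer. Each embedding lies in a proportion $j/d$ of the translates of $I$. The product formula now gives $1\le w\prod_p[L_p:\mf q_p]\cdot(\vol\mc B/Q)^{j/d}$.
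\end{proof}

\begin{prop}\label{prop:box}
Suppose $\vol\mc B\ge Q$. For $p\mid N$, let $(\mc Y_p,\alpha_p)$ be a chart of bounded complexity with values in $\Qb^d$. Let $Z\subset\mc B$. Suppose that for each $a\in Z$ and each $p$ there is a point $y$ with $\alpha_p(y)=a$ such that
\[
L_p(a):=d\alpha_p(T_y)+\mf q_p
\]
is contained in $\mc O^d$ and has volume at most $\theta_p$. Then $|Z|\ll N^\eps\vol\mc B\prod_p\theta_p$.
\end{prop}

\begin{proof}
After subdividing the box, we may assume $\vol\mc B=Q$. Put $\ell=\log N$. We may assume that $\ell$ is large, since otherwise all quantities are bounded. At negligible cost, fix each $\log[L_p(a):\mf q_p]$, and let $J$ be their sum. Then $0\le J\le c\ell$ for some bounded $c$, and we must show $\log|Z|\le J+o(\ell)$. For small $\eta>0$, put
\[
\Phi=\log|Z|-J+\eta J^2/\ell.
\]
This is $O(\ell)$, and it is decreasing in $J\in[0,c\ell]$.

For $(a,a')\in Z^2$, put $\Delta_p=\log[L_p(a)+L_p(a'):L_p(a)]$. Fix these numbers on a set $\Pi$ of $|Z|^2e^{-o(\ell)}$ pairs, and let $\Delta=\sum\Delta_p$.

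\emph{Suppose $\Delta\le\eta\ell$.} Choose $a'$ that is paired in $\Pi$ with $|Z|e^{-o(\ell)}$ elements $a$. For these, $L_p(a)\subset\varpi^{-\Delta_p-O(1)}L_p(a')$. Apply Lemma \ref{lem:sard} to the coordinates of $\alpha_p$ in a basis of $L_p(a')$. It shows that these $a$ lie in $O(1)$ cosets of $\varpi^{-\Delta_p-O(1)}L_p(a')$. By Lemma \ref{lem:linear}, $\log|Z|\le J+d\eta\ell+o(\ell)$. Hence $\Phi\le O(\eta\ell)$.

\emph{Suppose $\Delta>\eta\ell$.} Let $Z_+$ be the set of sums $a+a'$ over $\Pi$. It lies in $O(1)$ boxes of volume $Q$. Let $Z_-$ be the set of first coordinates in the largest fibre of $\Pi\to Z_+$. Then $|\Pi|\le|Z_+||Z_-|$.

The set $Z_+$ satisfies our hypotheses for the product chart, with lattices $L_p(a)+L_p(a')$. The set $Z_-$ satisfies them for a fibre of that chart, with lattices contained in $L_p(a)\cap L_p(a')$. So the new values of $J$ are at most $J+\Delta+o(\ell)$ and $J-\Delta+o(\ell)$. It follows that $\Phi_++\Phi_-\ge2\Phi+2\eta^3\ell-o(\ell)$. We replace $Z$ by whichever of $Z_\pm$ has the larger $\Phi$, and repeat.

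The second case can occur only $O(\eta^{-3})$ times, so the complexity stays bounded and we end in the first case. Since $\Phi$ has only increased, the original set satisfies $\log|Z|-J\le O(\eta\ell)$.
\end{proof}

\section{Congruence Subgroups}\label{sec:groups}

\subsection{Reduction to algebraic cosets}
For $p\mid N$, let $K_p^+$ be the subgroup generated by the pro-$p$ elements of $K'\cap K_p$. Put $K^+=\prod_{p\mid N}K_p^+$. This is a normal subgroup of $K'_N$.

\begin{prop}\label{prop:groups}
Let $\eta>0$. After replacing $K'$ by a subgroup of index $O_\eta(V^{O(\eta)})$, and $N$ by a bounded multiple, there are lattices $p^{O(l)}\mf g_0\subset\mf k_p\subset\mf g_0$ for $p^l\|N$ with the following properties.
\begin{enumerate}[(a)]
\item For each $g\in K'$ there is a chart of bounded complexity, with a map $k$ to the group, such that every element of $g_pK_p^+$ is the value of $k$ at a point $y$ with $dk(T_y)\,k^{-1}\subset\mf k_p$.
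\item $[K_p:K_p^+]\ll[\mf g_0:\mf k_p]$.
\item For each $f$, the set $O_f\cap K'_N$ meets only a negligible number of cosets of $K^+$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $e=\dim_\Q\mathrm{Res}_{F/\Q}\G$. Take $p_0$ and then $c$ large in terms of $\Gamma$ and $\eta$. Intersect $K'$ with $K_p(p^{\lfloor\eta l\rfloor})$ for all $p^l\|N$, and with $K_p(p^c)$ for $p\le p_0$. Let $L_p$ be the projection of $K'$ to $K_p$, and let $L_p^+$ be the subgroup generated by its pro-$p$ elements. For $p\le p_0$ we have $L_p=L_p^+$.

\emph{Proof of (c).} For $p>p_0$, apply (F2) to the reduction $\Delta$ of $L_p$. The units of the $\overline{\F}_p$-algebra generated by $A$ form a torus cut out by linear equations. Its subgroup stabilizing $\mathrm{Lie}\,H$ contains $A$, and it has boundedly many components by B\'ezout's theorem. Let $S$ be the identity component of this subgroup.

Then $\Delta$ has a normal subgroup of bounded index that contains $\Delta^+$ and lies in the connected group $SH$. Replace $K'$ by the preimage of these subgroups. This has negligible index. It contains all pro-$p$ elements of $K'$ for $p>p_0$, so it does not change $L_p^+$ for these $p$.

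A maximal torus of $SH$ has at most $r!$ elements with a given characteristic polynomial. So the elements of $\Delta$ with a given polynomial have at most $r!$ images in the torus $SH/H$. Therefore $O_f\cap L_p$ has boundedly many images in $L_p/L_p^+$. It remains to show that
\[
K_N'/K^+\longrightarrow\prod_{p\mid N}L_p/L_p^+
\]
is injective.

Let $p>p_0$. By Goursat's lemma, every composition factor of $L_p/(K'\cap K_p)$ is a composition factor of some $L_q$ with $q\ne p$. By (F1), it is not of Lie type in characteristic $p$. The group $(K'\cap K_p)/K_p^+$ has order prime to $p$. So $L_p/K_p^+$ has no composition factor of Lie type in characteristic $p$, and by (F1) it has a normal Sylow $p$-subgroup. Thus $L_p^+/K_p^+$ is a $p$-group. This also holds for $p\le p_0$.

The kernel of our map is therefore a subgroup of a product of $p$-groups for distinct $p$. Its $p$-part lies in $(K'\cap K_p)/K_p^+$, and so it is trivial.

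\emph{Proof of (a).} Let $\Lambda_p$ be the $\Z_p$-span of the logarithms of the pro-$p$ elements $u\in K'\cap K_p$. It is stable under $L_p$, and it contains $\log K_p(p^l)$.

By Cayley--Hamilton, $(\Ad u-1)^e$ is divisible in $\mathrm{End}(\Lambda_p)$ by $p$, and by $p^c$ when $p\le p_0$. The differential of $\exp$ at $\log u$ is $(\Ad u-1)/\log\Ad u$. It therefore preserves $\Lambda_p$ if $p>p_0$, and it maps $\Lambda_p$ into $p^{-e}\Lambda_p$ otherwise. Let $\mf k_p$ be the $\mc O$-span of $\Lambda_p$ in the first case and of $p^{-e}\Lambda_p$ in the second.

Put $M=(e+1)l$. Each $\xi=\log u$ satisfies $\xi^r\equiv0$ modulo $p^{\max(1,\lfloor\eta l\rfloor)}$, and $\xi\equiv0$ modulo $p^c$ when $p\le p_0$. Hence a truncation $\mathrm{Exp}$ of the exponential series, of bounded degree, agrees with $\exp$ modulo $p^M$ at $\xi$, together with its first derivatives.

By (F3), every element of $K_p^+$ is a product of $25$ pro-$p$ elements. So every $k\in g_pK_p^+$ has the form
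\[
k=g_p\,\mathrm{Exp}(\xi_1)\cdots\mathrm{Exp}(\xi_{25})+p^Mw,
\]
with $w$ an integral matrix. Take as coordinates the entries of $k$ and $w$ and the coordinates of the $\xi_i$ in a basis of $\Lambda_p$. Impose this equation and the equations of the group. At the points just described, $dk\,k^{-1}$ lies in the Lie algebra and in $\mf k_p+p^M\mathrm{Mat}_r(\mc O)$. It therefore lies in $\mf k_p$.

\emph{Proof of (b).} Choose a basis $\xi_1,\dots,\xi_e$ of $\Lambda_p$ among the logarithms. Put $\varphi(x)=\prod\exp(x_i\xi_i)\in K_p^+$ for $x\in\Z_p^e$. In this basis, $\det(d\varphi\,\varphi^{-1})$ is integral and equals $1$ at $0$. For $p>p_0$, its reduction modulo $p$ is a polynomial of bounded degree. For $p\le p_0$, it is a unit on a subgroup of bounded index. In both cases it is a unit on a set of measure $\gg1$.

Replace $\exp$ by $\mathrm{Exp}$ and project to $e$ suitable matrix entries. This gives a polynomial map $\Z_p^e\to\Z_p^e$ of bounded degree, whose Jacobian is $\gg\vol\mf k_p$ on a set of measure $\gg1$. By B\'ezout's theorem, its image has measure $\gg\vol\mf k_p$. Modulo $p^M$, the image lies in the projection of $K_p^+$. Hence $[K_p^+:K_p(p^M)]\gg p^{Me}\vol\mf k_p$, and (b) follows from $[K_p:K_p(p^M)]\ll p^{Me}$.
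\end{proof}

\section{Local Bounds}\label{sec:local}

Fix $p$. If $p\mid N$, let $\mf k=\mf k_p$. If $p\nmid N$, let $\mf k=\mf g_0$, and use the entries of $k$ as a chart for $K_p$. Put $v=\log[\mf g_0:\mf k]$. Over $\Qb$ the group is $\prod_\sigma\SL_n$. A pair of indices $a,b$ always refers to one factor $\sigma$, and sums over pairs include a sum over $\sigma$.

Write $f=\prod_jg_j^j$ with the $g_j$ monic, squarefree and coprime. Put $g=g_1$ and $s=\deg g$. In this section $f/g$ and $g(0)$ are fixed, and $g$ varies.

\subsection{The tangent lattice}
List the roots $z_1,\dots,z_n$ of $f$ in $\Qb$ with the simple roots first and equal roots adjacent. Put $z=\mathrm{diag}(z_a)$. Let $P$ be the standard parabolic subgroup whose Levi factor is the centralizer of $z$. Let $\mf u$ be its nilradical and $\bar{\mf u}$ the opposite one. Let $\mf z$ be the space of diagonal matrices of trace zero supported in the first $s$ places of each factor, and put $\mf z_0=\mf z\cap\mf g_0$.

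Consider the smooth variety of pairs $(k,P')$ conjugate to a pair $(z'u,P)$. Here $u$ is in the unipotent radical of $P$, and $z'/z$ is in the torus with Lie algebra $\mf z$. An element $k\in O_f\cap K_p$ and its flag of eigenspaces give a point of this variety. After conjugating $k$ and $\mf k$ by $\prod_\sigma\SL_n(\mc O)$, we may assume $P'=P$.

A tangent vector at this point is a triple $(Y,Z,R)\in\bar{\mf u}\oplus\mf z\oplus\mf u$. The flag moves by $Y$, the eigenvalues move by $dz=zZ$, and
\begin{equation}\label{eq:dk}
dk\,k^{-1}=(1-\Ad k)Y+Z+R.
\end{equation}
The subspace $Z=0$ is the tangent space of $O_f$. On $\mf u$, the map $1-\Ad k$ has determinant of absolute value $|D(f)|^{1/2}$, taken over all $\sigma$. So the form defining $\mu_f$ gives volume $1$ to the standard lattice in $\bar{\mf u}\oplus\mf u$.

Choose a dominant cocharacter $\nu$ defining $P$, and let $\mf g_{\ge j}$ be the $P$-stable filtration by its weights.

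\begin{dfn}
Let $\mc T$ be the lattice of triples $(Y,Z,R)$ such that
\[
dk\,k^{-1}\in\mf k,\qquad Y\in\mf g_0,\qquad[Y,\mf k\cap\mf g_{\ge j}]\subset\mf k+\mf g_{\ge j}\quad\text{for all }j.
\]
Let $\mc T_0$ be its intersection with $\{Z=0\}$.
\end{dfn}

The lattice $\mc T$ lies between the standard lattice and its multiple by $p^{O(l)}$.

Every subspace lies in a standard affine cell of the Grassmannian in which its coordinates, relative to a given lattice, are integral. Adjoin the following coordinates to the chart of Proposition \ref{prop:groups}(a):
\begin{itemize}
\item the eigenvalues $z_a$,
\item the cell coordinates of the flag of eigenspaces, relative to $\mc O^n$,
\item the cell coordinates of the subspaces $\mf g_{\ge j}$ attached to $P'$, relative to $\mf k$.
\end{itemize}
The last two conditions defining $\mc T$ say exactly that the cell coordinates have integral derivatives. We conclude:
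\begin{equation}\label{eq:chart}
\parbox{0.85\textwidth}{\emph{each coset $g_pK_p^+$ is covered by boundedly many charts of bounded complexity, in which $T_y$ maps into $\mc T$ at every point we consider.}}
\end{equation}

\begin{lem}\label{lem:fibre}
Fix $f$ and a coset. The elements of the coset in $O_f$ at which $\vol\mc T_0\le\theta$ have $\mu_f$-measure at most $O(\log(p^{l+1}|D(f)|^{-1}))^{O(1)}\,\theta$.
\end{lem}

\begin{proof}
At each point, choose matrix entries $x_1,\dots,x_e$ whose differentials have maximal determinant on $O_f$, where now $e=\dim_{\Q_p}O_f$. There are boundedly many choices, and we fix one. Let $\delta_j$ be the maximum of $|dx_j|$ on the vectors of $\mc T_0$ killed by $dx_1,\dots,dx_{j-1}$. The density of $\mu_f$ with respect to $dx_1\cdots dx_e$ is $\vol\mc T_0/\prod\delta_j$.

By \eqref{eq:dk}, each $\log\delta_j$ is $O(\log(p^{l+1}|D(f)|^{-1}))$. Fix them up to $O(1)$. By \eqref{eq:chart} and Lemma \ref{lem:sard}, given $x_1,\dots,x_{j-1}$, the coordinate $x_j\in\Z_p$ lies in a set of measure $O(\delta_j)$. So $x$ lies in a set of measure $O(\prod\delta_j)$. By B\'ezout's theorem, each value of $x$ comes from boundedly many of our points.
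\end{proof}

\subsection{Inequalities between root exponents}\label{ssec:ineq}
Perturb $\nu$ slightly to a dominant real cocharacter on which distinct roots take distinct nonzero values. Call the component of lowest weight of a vector its \emph{leading term}. The leading terms of the elements of $\mf k$ span a lattice
\[
\mf s\oplus\bigoplus_{a\ne b}\varpi^{f_{ab}}\mc O\,E_{ab},\qquad f_{ab}\ge0,
\]
of the same volume as $\mf k$, where $\mf s$ is diagonal. Put $y_{ab}=f_{ab}+f_{ba}$. Then
\begin{equation}\label{eq:v}
v=\sum_{a<b}y_{ab}+\log[\mf s_0:\mf s],
\end{equation}
where $\mf s_0$ is the diagonal part of $\mf g_0$.

In the same way, the leading terms of the components $Y$ of $\mc T$ span a lattice $\bigoplus\varpi^{g_{ab}}\mc O\,E_{ba}$. Here the sum is over $a<b$ with $z_a\ne z_b$, and $g_{ab}\ge0$. For these pairs, put
\[
\xi_{ab}=\xi_{ba}=g_{ab}+f_{ab}+\val(2).
\]
Let $\mf s_1=\mf s\cap\mf z$ and $\tau=\log[\mf z_0:\mf s_1]$. If $s\ge2$ and $a\le s$, put
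\[
\lambda_{ab}=\min\Bigl(\val(z_a-z_b),\ \min_{Z\in\mf s_1}\val(Z_a-Z_b)\Bigr).
\]

\begin{lem}\label{lem:roots}
The following hold whenever the terms are defined.
\begin{enumerate}[(a)]
\item $\varpi^{\xi_{ab}}(E_{aa}-E_{bb})\in2\mf s$.
\item $y_{ab}\le2\xi_{ab}$ and $y_{ab}\le\xi_{ab}+\lambda_{ab}$.
\item $y_{ab}\le\xi_{ac}+\xi_{bc}$ if $c<a,b$ or $c>a,b$.
\item For distinct $a,a'\le s$, we have $\xi_{aa'}\ge\lambda_{ab}$ for all $b\ne a$, and $\lambda_{aa'}\ge\min(\lambda_{ab},\lambda_{a'b})$ for all $b\ne a,a'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y$ come from $\mc T$, and let $W\in\mf k$ have its leading term in $\nu$-weight $j$. By the definition of $\mc T$, some element of $\mf k$ is congruent to $[Y,W]$ modulo $\mf g_{\ge j}$. The bracket of the two leading terms has $\nu$-weight less than $j$. If it is nonzero, it is therefore the leading term of this element. So the leading terms of the $Y$ normalize the lattice of leading terms of $\mf k$.

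Bracketing $E_{ba}$ with $E_{ab}$ gives (a). Bracketing $E_{ba}$ with $\mf s$ gives $f_{ba}\le g_{ab}+\val(Z_a-Z_b)$ for every $Z\in\mf s$. The leading term of \eqref{eq:dk} gives $f_{ba}\le g_{ab}+\val(z_a-z_b)$. Together with (a), these prove (b).

If $c<a,b$, then $[E_{ac},E_{cb}]=E_{ab}$ gives $f_{ab}\le g_{ca}+f_{cb}$. Adding the same inequality with $a$ and $b$ exchanged gives (c). The case $c>a,b$ is symmetric. Finally, (d) follows from (a) and the ultrametric inequality.
\end{proof}

Divide $\{1,\dots,n\}$ into \emph{blocks}. One block is $\{1,\dots,s\}$, if $s>0$, and there is one more for each repeated root. Let $n_0$ be the size of the largest block. Define
\[
A=\sum_{a<b\le s}\xi_{ab},\qquad\Lambda=\sum_{a<b\le s}\lambda_{ab},\qquad U=A+\Lambda,
\]
and let $C$ be the sum of the $\xi_{ab}$ over pairs in different blocks. Write $U^\sigma$ for the part of $U$ that comes from the factor $\sigma$. Let $\mf z'$ be the lattice generated by $\mf s_1$ and the components $Z$ of $\mc T$.

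\begin{lem}\label{lem:volume}
We have $\vol\mc T_0\cdot\vol\mf z'\ll e^{-A-C-\tau}$. In particular $\vol\mc T_0\ll e^{-A-C}$.
\end{lem}

\begin{proof}
The part of $\mc T$ with $Y=0$ is $\mf k\cap(\mf z+\mf u)$. Let $\mf z''$ be its projection to $\mf z$. Then $\vol\mc T\asymp e^{-A-C}\vol\mf z''$. We also have $\vol\mc T=\vol\mc T_0\cdot\vol Z(\mc T)$. Since $\mf z''\subset\mf s_1\cap Z(\mc T)$, we have $\vol\mf z'\cdot\vol\mf z''\le\vol Z(\mc T)\cdot\vol\mf s_1$. Combining these gives the first claim. The second follows from $\mf z'\supset\mf s_1$.
\end{proof}

\begin{lem}\label{lem:index}
We have $C\ge\frac{n-n_0}{2n}\,v$. If $s\ge2$, then $C+U\ge\frac{s-1}{n-1}(v-\tau)$.
\end{lem}

\begin{proof}
We bound the terms of \eqref{eq:v}. For the first claim we may assume $n_0<n$.

By Lemma \ref{lem:roots}(b), the pairs in different blocks contribute at most $2C$. For a pair inside a block, average Lemma \ref{lem:roots}(c) over the indices $c$ outside that block. These pairs contribute at most $2C(n_0-1)/(n-n_0)$ in total.

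By Lemma \ref{lem:roots}(a), $\log[\mf s_0:\mf s]$ is at most the sum over $\sigma$ of the weight of a minimal spanning tree in the complete multipartite graph on the blocks, with edge weights $\xi$. That weight is $\int_0^\infty(\kappa(x)-1)\,dx$, where $\kappa(x)$ counts the components of the subgraph $\{\xi\le x\}$. The graph has edge connectivity $n-n_0$. So if $\kappa(x)>1$, at least $\kappa(x)(n-n_0)/2$ edges have $\xi>x$. Hence $\log[\mf s_0:\mf s]\le2C/(n-n_0)$. The three bounds add up to $2nC/(n-n_0)$.

For the second claim, let $m=n-s$ and $C_1=\sum_{a\le s<b}\xi_{ab}\le C$. There are four contributions.
\begin{itemize}
\item The pairs $a<a'\le s$ contribute at most $U$.
\item For $b>s$, Lemma \ref{lem:roots}(d) gives $\xi_{aa'}+\lambda_{aa'}\ge\lambda_{ab}+\lambda_{a'b}$. Hence $(s-1)\sum_a\lambda_{ab}\le U^\sigma$. So the pairs $a\le s<b$ contribute at most $C_1+mU/(s-1)$.
\item If $m\ge1$, average Lemma \ref{lem:roots}(c) over $c\le s$. The pairs $s<b<b'$ contribute at most $(m-1)C_1/s$.
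\item For each $a\le s$, the $E_{aa}-E_{bb}$ with $b>s$ give a basis of one factor of $\mf s_0/\mf z_0$. Averaging over $a$ gives $\log[\mf s_0:\mf s]-\tau\le C_1/s$.
\end{itemize}
Altogether $v-\tau\le\frac{n-1}{s-1}U+\frac nsC_1\le\frac{n-1}{s-1}(U+C)$.
\end{proof}

\subsection{Congruences on the characteristic polynomial}\label{ssec:width}
Assume $s\ge2$. Moving the eigenvalues by $Z\in\mf z$ changes $g$ by
\[
\chi_z(Z)=-\sum_{a\le s}z_aZ_a\,\frac{g(t)}{t-z_a}.
\]
In each factor this lies in the span of $t,\dots,t^{s-1}$. The determinant of $\chi_z$ has absolute value $\prod_{a<b\le s}|z_a-z_b|$.

Divide the exponents $1,\dots,s-1$ into \emph{packets} $I_1,I_2,\dots$. We require that each union $I_i\cup I_{i+1}\cup\cdots$ is an interval, and that $I_i$ consists of one or both of its endpoints. Put $\iota_i=|I_1|+\dots+|I_i|$.

For a lattice $L$ of such polynomials, take the elements that vanish on all earlier packets. Let $\gr_iL$ be their projection to the coefficients in $I_i$. Let $\mf q_i$ be the lattice in these coefficients whose entries in the factor $\sigma$ are the multiples of $\varpi^{c_i^\sigma}$, where
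\[
c_i^\sigma=\frac{\iota_i+1}{s(s-1)}\,U^\sigma.
\]

\begin{lem}\label{lem:width}
For every lattice $\mf y$ in $\mf z$ that contains $\mf s_1$,
\[
\prod_i\vol\bigl(\gr_i\chi_z(\mf y)+\mf q_i\bigr)\le e^{-\Lambda}\vol\mf y.
\]
\end{lem}

\begin{proof}
Work first in one factor, and let $S\subset\{1,\dots,s\}$ have size $w\ge2$. Let $x_S$ be the least $x$ for which the graph $\{\xi\le x\}$ on $S$ is connected. We claim that for every $a\in S$,
\begin{equation}\label{eq:cost}
(w-1)\Bigl(x_S+\sum_{b\in S\setminus\{a\}}\lambda_{ab}\Bigr)\le\sum_{\{b,b'\}\subset S}(\xi_{bb'}+\lambda_{bb'}).
\end{equation}
For $x\ge0$, let $u$ be the size of the set consisting of $a$ and the $b\in S$ with $\lambda_{ab}>x$. Suppose $u\ge2$. By Lemma \ref{lem:roots}(d), all pairs inside this set have $\lambda>x$, and all pairs that meet it have $\xi>x$. So $u(w-1)$ of the numbers on the right of \eqref{eq:cost} exceed $x$. If $u=1$ and $x<x_S$, at least $w-1$ of them do. Integrating over $x$ proves the claim.

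By averaging, for each $i$ and $\sigma$ there is a set $S$ of size $w=\iota_i+1$ for which the right side of \eqref{eq:cost} is at most $(w-1)c_i^\sigma$. Put $g_S=\prod_{a\in S}(t-z_a)$. Let $L(z)$ be generated by $\chi_z(\mf y)$ and, for all $i$ and $\sigma$, the polynomials
\[
\varpi^{c_i^\sigma}\,t^jg/g_S,\qquad1\le j\le w-1.
\]
The polynomial $g/g_S$ has degree $s-1-\iota_i$, and its extreme coefficients are units. One or two of its shifts therefore show that $\gr_iL(z)\supset\mf q_i$. So the left side of the lemma is at most $\vol L(z)$.

Keep the sets $S$ and the exponents fixed, and replace $z$ by $z'=z(1+Z)$ with $Z\in\mf s_1$. The generators of $L(z')$ are polynomials in $Z$, and $\vol L(z')$ is the largest of their minors. The residue field of $\mc O$ is infinite. So we can choose $Z$ at which all these minors, all $z'_a$ and all $z'_a-z'_b$ attain their maximal absolute values. Then $\vol L(z)\le\vol L(z')$, the $z'_a$ are units, and $\val(z_a'-z_b')=\lambda_{ab}$.

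Now form $g$ and $g_S$ from $z'$. The vector supported on $S$ with entries $-(z'_a)^{j-1}/g_S'(z_a')$ has trace zero. By partial fractions, $\chi_{z'}$ maps it to $t^jg/g_S$. By \eqref{eq:cost} and Lemma \ref{lem:roots}(a), its multiple by $\varpi^{c_i^\sigma}$ lies in $\mf s_1$. Hence $L(z')=\chi_{z'}(\mf y)$, and this has volume $e^{-\Lambda}\vol\mf y$.
\end{proof}

\section{Summing over Conjugacy Classes}\label{sec:sum}

\subsection{Heights and boxes}
Let $s_j=\deg g_j$, $\rho_j=\rho(g_j)$ and $\rho'=\sum_{j\ge2}\rho_j$. As before, $s=s_1$ and $m=n-s$. Let $u$ be the largest value of $js_j$ with $j\ge2$ and $s_j\ge2$. If there is no such $j$, put $u=0$ and $u/m=0$.

\begin{lem}\label{lem:heights}
We have $\rho'\le\frac u{4n}\rho(f)$. If $s\ge2$, then
\[
\rho_1+\rho'\le\max\Bigl(\frac{s-1}{n-1},\frac u{4m}\Bigr)\rho(f).
\]
\end{lem}

\begin{proof}
For independent real random variables $x,y$ with independent copies $x',y'$, we have $2\,\mathbb E|x-y|\ge\mathbb E|x-x'|+\mathbb E|y-y'|$. Indeed, the difference is twice the squared $L^2$-distance between the distribution functions. Apply this to the logarithms of the roots of each pair $g_j,g_{j'}$. We get
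\[
\rho(f)\ge n\sum_j\frac j{s_j}\rho_j,\qquad\rho(f/g)\ge m\sum_{j\ge2}\frac j{s_j}\rho_j.
\]
If $j\ge2$ and $\rho_j\ne0$, then $s_j/j\le u/4$. This gives the first claim, and also $\rho'\le\frac u{4m}\rho(f/g)$.

For $b>s$, the triangle inequality gives $(s-1)\sum_{a\le s}|h_a-h_b|\ge\sum_{a<a'\le s}|h_a-h_{a'}|$. Hence $\rho(f)\ge\frac{n-1}{s-1}\rho_1+\rho(f/g)$, and the second claim follows.
\end{proof}

\begin{lem}\label{lem:concave}
Let $b_0,\dots,b_s$ be concave with $b_0=b_s=0$. Suppose that at least $\iota\ge1$ of $b_1,\dots,b_{s-1}$ are at most $\beta$. Then $\beta\ge\frac{\iota+1}{s(s-1)}\sum b_i$.
\end{lem}

\begin{proof}
If $\iota=1$, then $b_i\le i\beta$ up to reversing the sequence, and the claim follows. It is also clear if $\iota=s-1$. Otherwise put $M=s-\iota\ge2$.

There are $l,l'\ge0$ with $l+l'=\iota$ such that the first $l$ and the last $l'$ of these terms are at most $\beta$. By concavity, $b_{l+x}\le\beta(1+\min(x/l,(M-x)/l'))$ for $0<x<M$. Therefore $\sum b_i\le\beta(s-1+M^2/(2\iota))$. It remains to see that $(\iota+1)M^2\le2\iota(s-1)(M-1)$. This holds because $s-1\ge M+1$ and $(\iota-1)M^2\ge2\iota$.
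\end{proof}

Suppose that the degrees $s_j$ are fixed, and that the $h_a^\sigma$ are fixed up to $O(1)$. The units $g_j(0)$ then take boundedly many values, and we fix them too. We describe the range of the other coefficients of $g$. The same description applies to every $g_j$.

For each $\sigma$, subtract the mean from $h_1^\sigma,\dots,h_s^\sigma$ and add up the $s-i$ largest of the results. Let $b_i$ be the sum of these numbers over $\sigma$. The sequence $b_i$ is concave, vanishes at both ends, and has sum $\rho_1$.

In the inner case, the coefficient $a_i$ of $t^i$ lies in a box in $\mc O_F$ of volume $O(e^{b_i})$. We take the packets to be single exponents, in increasing order of $b_i$. By concavity, this can be done as required in \S\ref{ssec:width}.

In the outer case, $\bar a_i=a_{s-i}/a_0$ and $a_0\bar a_0=1$. We take the packets $\{i,s-i\}$ from the outside in, and replace $b_i$ by $(b_i+b_{s-i})/2$. A packet of size two is one element of $\mc O_E$, lying in a box of volume $O(e^{2b_i})$. For the middle coefficient, write $a_0=a_0'\eps_0/\bar\eps_0$, where $\eps_0$ is a unit of norm one and $a_0'$ lies in a fixed finite set. Then $a_{s/2}/\eps_0$ lies on one of finitely many $F$-lines. So a fixed multiple of it lies in a box in $\mc O_F$ of volume $O(e^{b_{s/2}})$.

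In both cases, the packet $I$ ranges over a box of volume $O(\exp\sum_{i\in I}b_i)$. In particular, there are $O(e^{\rho'})$ possibilities for $f/g$.

\subsection{The main estimate}

\begin{thm}\label{thm:classes}
Let $K'$ be as in Proposition \ref{prop:groups}, and let $X\ge V$. Then
\[
\sum_{\rho(f)\le\log X}\mu_f(K_N')\ll X^{1+\eps}/V.
\]
\end{thm}

\begin{proof}
We ignore negligible factors, and the corresponding errors $o(\log X)$ in exponents. Fix the $s_j$, the $h_a^\sigma$ and the $g_j(0)$ as above, and then fix $f/g$.

Section \ref{sec:local} attaches numbers to each $k\in O_f\cap K_N'$ and each $p\mid N$; the choices involved can be made measurably. At every $p$, we fix
\begin{itemize}
\item the numbers $A$, $\Lambda$, $C$, $U^\sigma$ and $\tau$,
\item the logarithms of $\vol\mc T_0$ and $\vol\mf z'$,
\item the logarithms of the factors in Lemma \ref{lem:width}, for $\mf y=\mf z'$ and for $\mf y=\mf z_0$.
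\end{itemize}
All of these are $O(\log p^l)$. Let $W$ be the set of $k$ with these values. From now on, $v$, $A$, $\Lambda$, $C$, $U$ and $\tau$ denote sums over $p\mid N$, and volumes denote products over $p\mid N$.

Put $\varrho=\log[K_N':K^+]\ge0$ and $\delta=\log(X/V)\ge0$. By Proposition \ref{prop:groups}(b),
\begin{equation}\label{eq:budget}
\rho(f)\le v-\varrho+\delta.
\end{equation}

\emph{Step 1: counting polynomials.} Suppose $s\ge2$. Add a constant to $b_1,\dots,b_{s-1}$ so that their sum becomes $B=\max(\rho_1,U)$. This enlarges the boxes. By Lemma \ref{lem:concave}, the box for the packet $I_i$ now has volume at least the product over $p$ of the indices of the $\mf q_i$.

Choose the packets of $g$ one after another, and apply Proposition \ref{prop:box} to each, with the earlier packets fixed. We do this in two ways.

First use the charts \eqref{eq:chart} for one coset of $K^+$. Their tangent vectors move the packet $I_i$ inside $\gr_i\chi_z(\mf z')$. By Lemma \ref{lem:width}, the number of $g$ that arise from the part of $W$ in this coset is at most $e^{B-\Lambda}\vol\mf z'$.

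Next use the chart whose only coordinates are the $z_a$. Its tangent lattice is $\mf z_0$. The same argument shows that the number of $g$ that arise from all of $W$ is at most $e^{B-\Lambda}$.

If $s\le1$, there is a single $g$, and both bounds hold with $B=A=\Lambda=\tau=0$.

\emph{Step 2: summing volumes.} By Lemma \ref{lem:fibre}, the part of $W$ in one coset has $\mu_f$-measure at most $\vol\mc T_0$. There are $e^\varrho$ cosets. So the first count and Lemma \ref{lem:volume} give
\[
\sum_g\mu_f(W)\le e^{B-\Lambda-A-C}\,e^{\varrho-\tau}.
\]
On the other hand, by Proposition \ref{prop:groups}(c), each class meets only a negligible number of cosets. So the second count gives the same bound without the factor $e^{\varrho-\tau}$.

There are $O(e^{\rho'})$ choices of $f/g$. It therefore suffices to show that, whenever $W$ is not empty,
\begin{equation}\label{eq:goal}
\rho'-C+(\rho_1-U)_+-(\tau-\varrho)_+\le\delta.
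\end{equation}

\emph{Step 3: proof of \eqref{eq:goal}.} If $u>0$, there are at least two blocks of equal size whose sizes total $u$. Hence $n-n_0\ge u/2$. Lemmas \ref{lem:heights} and \ref{lem:index} and \eqref{eq:budget} then give
\[
\rho'\le\frac u{4n}(v+\delta)\le C+\delta.
\]
This also holds if $u=0$, and it proves \eqref{eq:goal} when $\rho_1\le U$.

Now suppose $\rho_1>U$, so that $s\ge2$. Put $\kappa=(s-1)/(n-1)$. If $\kappa\ge u/(4m)$, the same lemmas give
\[
\rho_1+\rho'\le\kappa(v-\tau)+\kappa(\tau-\varrho)+\delta\le C+U+(\tau-\varrho)_++\delta,
\]
which is \eqref{eq:goal}.

Finally, suppose $\kappa<u/(4m)$. Then $\kappa<1/4$, and so $m\ge n/2$. If $\{1,\dots,s\}$ is a largest block, then $(n-n_0)/n\ge1/2\ge u/(2m)$. Otherwise $(n-n_0)/n\ge(s+u/2)/(s+m)\ge u/(2m)$. In both cases $C\ge uv/(4m)$. Hence $\rho_1+\rho'\le C+\delta$, and \eqref{eq:goal} follows.
\end{proof}

\section{Multiplicities and Lattice Points}\label{sec:mult}

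\subsection{A Hilbert--Schmidt bound}
Let $R$ be the representation of $G$ on $L^2(\Gamma'\bs G)$.

\begin{thm}\label{thm:HS}
For every congruence subgroup $\Gamma'$ and every $X\ge1$,
\[
\|R(\1_{B_X})\|_{\mathrm{HS}}^2\ll(XV)^\eps X^2(X^2+V).
\]
\end{thm}

\begin{proof}
The left side can only increase when $\Gamma'$ shrinks. Taking $\eta$ small, we may therefore assume that $K'$ is as in Proposition \ref{prop:groups}. We have
\[
\|R(\1_{B_X})\|_{\mathrm{HS}}^2=\int_{\Gamma'\bs G}\sum_{\gamma\in\Gamma'}(\1_{B_X}*\1_{B_X})(x^{-1}\gamma x)\,dx.
\]
Since $\Xi(g)\ge\|g\|^{-1}$ and $\Xi$ is spherical,
\[
\1_{B_X}*\1_{B_X}\le X\,\1_{B_X}*\Xi=X\,\Xi\int_{B_X}\Xi\ll X^{2+\eps}\,\Xi.
\]
The convolution is supported in $B_{X^2}$. Apply Lemma \ref{lem:geom} with radius $\max(X^2,V)$. By Lemmas \ref{lem:fibre} and \ref{lem:volume} with $\mf k=\mf g_0$, the product over $p\nmid N$ is negligible. Theorem \ref{thm:classes} bounds the remaining sum by $\max(X^2,V)^{1+\eps}/V$.
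\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Every $g$ is a product of two elements of norm $\|g\|^{1/2}$. So for any fixed $c$ there is a $c'$ with $\1_{B_{cX}}\ll\1_{B_{c'\sqrt X}}*\1_{B_{c'\sqrt X}}$. Integrate over the translates of a bounded fundamental domain for $\Gamma$. This bounds the average in the theorem by $O(V^{-1}\|R(\1_{B_{c'\sqrt X}})\|^2_{\mathrm{HS}})$, and Theorem \ref{thm:HS} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
Let $\phi$ be a $K_\infty$-finite matrix coefficient of $\pi$. Apply $R$ to the function $\1_{B_X}\bar\phi/|\phi|$. The kernel of this operator is dominated by that of $R(\1_{B_X})$. Hence
\begin{equation}\label{eq:SX}
m(\pi,\Gamma')\Bigl(\int_{B_X}|\phi|\Bigr)^2\ll_\phi\|R(\1_{B_X})\|^2_{\mathrm{HS}}.
\end{equation}
If $p(\pi)=2$, take $X$ to be a constant. Now suppose $p:=p(\pi)>2$.

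On the open chamber, $\phi(e^H)$ has a convergent expansion $\sum_\nu P_\nu(H)e^{\nu(H)}$ with polynomial coefficients. For $t\ge2$, the matrix coefficients of $\pi$ lie in $L^{t+\eps}$ for all $\eps>0$ if and only if $\mathrm{Re}\,\nu(H_i)\le-\frac2t\rho(H_i)$ for all their exponents $\nu$ and all fundamental coweights $H_i$ (\cite{CM}, \cite[Ch.~VIII]{Kna}). So we can choose $\phi$ and $H_i$ such that the maximum of $\mathrm{Re}\,\nu(H_i)$ equals $-\frac2p\rho(H_i)$.

For $H$ in a small open subset of the chamber, we then have
\[
\phi(e^{H+xH_i})=e^{-2x\rho(H_i)/p}\Bigl(\sum_jc_j(H)x^{k_j}e^{\sqrt{-1}\,\theta_jx}+o(1)\Bigr)\qquad(x\to\infty).
\]
The sum is finite, and we may assume that it is nonzero for each such $H$. Its $L^1$-norm on unit intervals in $x$ is bounded below, because distinct exponentials are linearly independent. By $K_\infty$-finiteness, $\iint|\phi(k_1gk_2)|\,dk_1\,dk_2\gg|\phi(g)|$. Integrating in Cartan coordinates gives $\int_{B_X}|\phi|\gg X^{2-2/p}$ for all large $X$.

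Take $X$ to be a large constant multiple of $V^{1/2}$. Then \eqref{eq:SX} and Theorem \ref{thm:HS} give $m(\pi,\Gamma')V^{2-2/p}\ll V^{2+\eps}$.
\end{proof}

\end{document}
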